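\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{si}[thm]{Situation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
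\title{Gonality Growth of Teichm\"uller Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the gonality of a Teichm\"uller curve in $\cM_g$ is bounded below by a power of its volume, with constants depending only on $g$. This holds in every genus and every stratum, for arithmetic and non-arithmetic curves alike. Consequently $\cM_g$ contains only finitely many Teichm\"uller curves of bounded gonality, and all but finitely many have only finitely many algebraic points of bounded degree. The proof uses no spectral gap. It rests on a power-saving bound for the number of small eigenvalues of a Teichm\"uller curve, which we also establish.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The gonality of an algebraic curve is the least degree of a non-constant map from the curve to $\PP^1$. It is the first invariant of Brill-Noether theory, and it also governs arithmetic: by a theorem of Frey (\cite{Frey}), a curve over a number field with infinitely many points of degree at most $e$ has gonality at most $2e$. When curves arise in an infinite family as moduli spaces, a basic problem is therefore to decide whether their gonality tends to infinity. Growth of the genus does not suffice, as hyperelliptic curves show.

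For modular curves the problem was solved by Zograf and Abramovich (\cite{Zog}, \cite{Abr}). They combined Selberg's spectral gap with the eigenvalue inequality of Yang and Yau (\cite{YY}), and obtained a bound which is linear in the volume. Ellenberg, Hall and Kowalski extended this method to families of covers whose coset graphs are expanders, or nearly so (\cite{EHK}). A different approach, due to Hwang and To, bounds the gonality of a compact hyperbolic surface in terms of its injectivity radius (\cite{HT}).

Teichm\"uller curves are the algebraic curves in $\cM_g$ which are totally geodesic for the Teichm\"uller metric. Following Veech (\cite{Veech}), they are quotients of the upper half plane by groups of affine symmetries of flat surfaces. For every $g\ge2$ there are infinitely many, and those generated by square-tiled surfaces are finite covers of the modular curve. These covers are in general not congruence covers, so Selberg's theorem says nothing about them. McMullen has conjectured that in the stratum $\mathcal H(2)$ their coset graphs nevertheless form an expander family (see \cite{JM}). The same question makes sense in every stratum, and a positive answer would force the gonality to grow.

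Several results point in this direction. There are finitely many Teichm\"uller curves of bounded volume in $\cM_g$ (\cite{McM}, \cite{SW}). The genus was computed for the Weierstrass curves in $\cM_2$ by Mukamel (\cite{Muk}), and for the Prym curves in $\cM_3$ by Torres-Teigell and Zachhuber (\cite{TZ}). Jeffreys and Matheus showed that the coset graphs in $\mathcal H(2)$ are eventually non-planar (\cite{JM}). Mohammadi and Rafi proved that Teichm\"uller curves in a stratum converge to the hyperbolic plane in the sense of Benjamini and Schramm (\cite{MR}).

These results concern topology or local geometry, and we know of no earlier lower bound for the gonality which applies to all Teichm\"uller curves of $\cM_g$. In this paper we show that the gonality does tend to infinity, at a polynomial rate.

\begin{thm}\label{main}
For every $g\ge2$ there is a constant $c>0$ with the following property. If $V$ is a Teichm\"uller curve in $\cM_g$, generated in a stratum of complex dimension $h$, then
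$$\gon(V)\ \ge\ c\,\frac{\vol(V)^{1/(h-1)}}{\log^3(2+\vol(V))}.$$
\end{thm}

Since $h\le 6g-6$, the exponent is always at least $1/(6g-7)$. We deduce that $\cM_g$ contains at most $Ck^{(6g-6)^2}$ Teichm\"uller curves of gonality at most $k$ (Corollary \ref{count}), and we obtain a finiteness statement for points of bounded degree (Corollary \ref{points}).

The method is to tolerate small eigenvalues and count them. By an argument of Korevaar (\cite{Kor}), a pencil of degree $k$ produces on the order of $\vol(V)/k$ small eigenvalues. It is therefore enough to show that their number is much smaller than the volume. This is our second result.

\begin{thm}\label{density}
For every $g\ge2$ there is a constant $C$ with the following property. Let $V$ and $h$ be as in Theorem \ref{main}, and let $\frac12<\sigma\le1$. Then the number of Laplace eigenvalues of $V$ in $[0,\sigma(1-\sigma)]$ is at most
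$$C\,(\sigma-\tfrac12)^{-2}\,\vol(V)^{1-\frac{2\sigma-1}{h-1}}\,\log^2(2+\vol(V)).$$
\end{thm}

This is a density theorem of the kind proved for congruence groups by Huxley and by Sarnak and Xue (\cite{Hux}, \cite{SX}), and we follow their method. Where they count integer matrices satisfying a congruence, we use the fact that all Teichm\"uller curves of a stratum draw their closed geodesics from one common supply, which was counted by Eskin, Mirzakhani and Rafi (\cite{EMR}). Theorem \ref{density} may be viewed as a quantitative spectral counterpart of \cite{MR}. We do not prove a spectral gap, nor the linear growth of gonality that would follow from one.

The paper is arranged as follows. Section 2 fixes notation. In Section 3 we extract the one property of Teichm\"uller curves that is needed. Section 4 produces small eigenvalues from a pencil, and Section 5 bounds their number. We combine the two estimates in Section 6. Some elementary computations in the hyperbolic plane are left to the appendix.

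\section{Notations and Convention}
\noindent\textbf{Notation 1} $\HH$ is the upper half plane with its metric of curvature $-1$. We write $d$ for the distance, $\mu$ for the area measure, and $B(z,R)$ for the open ball with center $z$ and radius $R$.

\medskip
\noindent\textbf{Notation 2} Let $\Gamma\subset\PSL_2(\RR)$ be a lattice and $S=\Gamma\backslash\HH$. Then $\vol(S)$ is the area of $S$, and $\gon(S)$ is the gonality of the compact Riemann surface obtained by filling in the cusps.

\medskip
\noindent\textbf{Notation 3} The spectrum of the Laplacian of $S$ below $\frac14$ consists of finitely many eigenvalues with square integrable eigenfunctions (see \cite{Iwa}). We write them as $s(1-s)$ with $\frac12<s\le1$. For $\frac12<\sigma\le1$, let $N_S(\sigma)$ be the number of them, with multiplicity, for which $s\ge\sigma$. The constant function gives $N_S(\sigma)\ge1$.

\medskip
\noindent\textbf{Notation 4} If $\Gamma$ is torsion-free, $\cP_S$ is the set of primitive oriented closed geodesics of $S$. We write $\ell(\gamma)$ for the length of $\gamma\in\cP_S$, and set
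$$P_S(L)=\bigl|\{\gamma\in\cP_S:\ell(\gamma)\le L\}\bigr|,\qquad
G_S(R)=\sum_{\gamma\in\cP_S,\ \ell(\gamma)\le2R}e^{-\ell(\gamma)/2}.$$

\noindent\textbf{Notation 5} $\cQ$ is a stratum of holomorphic quadratic differentials on compact Riemann surfaces of genus $g\ge2$. We fix the orders of the zeros, and whether or not the differential is the square of a $1$-form. If there are $n$ distinct zeros, the complex dimension $h$ of $\cQ$ is $2g+n-1$ for squares and $2g+n-2$ otherwise. Thus $3\le h\le6g-6$. The locus of differentials of area one is $\cQ^1$.

\medskip
\noindent\textbf{Convention} The letters $c$ and $C$ denote positive constants, which may change from line to line. In Sections 3 and 6 they depend only on $g$. In Section 4 they are absolute. In Section 5 and the appendix they depend only on the number $\ell_0$ of Situation \ref{sit}.

\section{Closed Geodesics on Teichm\"uller Curves}
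The group $\PSL_2(\RR)$ acts on $\cQ^1$ by composition with the flat charts. The stabilizer $\Gamma$ of $(X,q)$ is the \emph{Veech group}. It is the image of the group $\Aff(X,q)$ of orientation-preserving affine automorphisms under the derivative map.

\begin{defn}
If $\Gamma$ is a lattice, we call $V=\Gamma\backslash\HH$ the \textbf{Teichm\"uller curve} generated by $(X,q)$.
\end{defn}

The curve $V$ is the normalization of the image in $\cM_g$ of the orbit of $(X,q)$. Depending on conventions, this identification may involve a complex conjugation, which changes none of the invariants we consider. The orbit itself is identified with the unit tangent bundle of the orbifold $V$.

The \emph{Teichm\"uller flow} is the action of the matrices $\mathrm{diag}(e^t,e^{-t})$. On the orbit of $(X,q)$ it is the geodesic flow of $V$, run at speed $2$. We use the following count, which for the principal stratum is due to Eskin and Mirzakhani (\cite{EM}).

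\begin{thm}[\cite{EMR}]\label{emr}
There is a constant $C$ such that, for every $T>0$, the Teichm\"uller flow on $\cQ^1$ has at most $Ce^{hT}$ closed orbits of period at most $T$.
\end{thm}

The result of \cite{EMR} is in fact the asymptotic formula $e^{hT}/hT$ for each connected component. There are finitely many strata and components in genus $g$, so one constant serves for all of them.

It is convenient to remove the orbifold points of $V$.

\begin{prop}\label{cover}
There are constants $m_0$, $\ell_0>0$ and $C$, depending only on $g$, with the following property. Every Teichm\"uller curve $V=\Gamma\backslash\HH$ generated in $\cQ$ has a cover $S=\Gamma'\backslash\HH$ of degree $m\le m_0$ such that:
\begin{enumerate}
\item $\Gamma'$ is torsion-free;
\item every closed geodesic of $S$ has length at least $\ell_0$;
\item $P_S(L)\le Ce^{hL/2}$ for all $L>0$;
\item $G_S(R)\le Ce^{(h-1)R}$ for all $R\ge1$.
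\end{enumerate}
\end{prop}
\begin{proof}
Let $\Gamma'$ be the image in $\Gamma$ of the kernel of the action of $\Aff(X,q)$ on $H_1(X,\FF_3)$. Its index $m$ is at most $m_0=|\Sp_{2g}(\FF_3)|$.

Suppose that an element $\psi$ of this kernel has derivative of finite order. The derivative fixes a point of $\HH$, so $\psi$ is a holomorphic automorphism for the corresponding complex structure. A holomorphic automorphism which acts trivially on $H_1(X,\FF_3)$ is the identity, by Serre's lemma. This proves (1).

The unit tangent bundle of $S$ is a cover of degree $m$ of the orbit of $(X,q)$. A geodesic $\gamma\in\cP_S$ therefore covers a closed orbit of the Teichm\"uller flow of period at most $\ell(\gamma)/2$, and at most $m$ elements of $\cP_S$ lie over the same closed orbit. Now (3) follows from Theorem \ref{emr}. The same theorem shows that there are finitely many closed orbits of period at most $1$. Their periods thus have a positive lower bound, which gives (2).

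Finally, grouping the geodesics according to $j=\lceil\ell(\gamma)\rceil$, we get
$$G_S(R)\le\sum_{j=1}^{\lceil2R\rceil}e^{-(j-1)/2}P_S(j)\le C\sum_{j=1}^{\lceil2R\rceil}e^{(h-1)j/2}\le Ce^{(h-1)R}.\qedhere$$
\end{proof}

\begin{rem}
The bounds in (3) and (4) do not involve $\vol(S)$, and they are the only feature of Teichm\"uller curves used in the proofs of the two theorems. They do not prevent $S$ from having short geodesics. They say that when the volume is large, short geodesics are scarce compared with it.
\end{rem}

\section{Pencils and Small Eigenvalues}
In this section we show that a curve of small gonality has many small eigenvalues. The argument is Korevaar's (\cite{Kor}), in the form given to it by Grigor'yan, Netrusov and Yau (\cite{GNY}). We include it because our surfaces are not compact.

Give $\PP^1$ the metric of the unit sphere, with distance $\delta$. An \emph{annulus} is a set
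$$U=\{x:r_1\le\delta(x,a)<r_2\},\qquad 0\le r_1<r_2,$$
and its double is $2U=\{x:r_1/2\le\delta(x,a)<2r_2\}$. The following is the case of the sphere in the decomposition theorem of \cite{GNY}.

\begin{thm}[\cite{GNY}, Theorem 1.1]\label{gny}
There is an absolute constant $c_1>0$ with the following property. For every finite non-atomic Borel measure $\nu$ on $\PP^1$ and every integer $j\ge1$, there are annuli $U_1,\dots,U_j$ such that the doubles $2U_i$ are pairwise disjoint and $\nu(U_i)\ge c_1\nu(\PP^1)/j$ for all $i$.
\end{thm}

\begin{prop}\label{lower}
Let $S$ be a complete hyperbolic surface of finite area, and let $\frac12<\sigma<1$. Then
$$N_S(\sigma)\ \ge\ c\,\sigma(1-\sigma)\,\frac{\vol(S)}{\gon(S)}.$$
\end{prop}
\begin{proof}
Write $A=\vol(S)$ and $k=\gon(S)$. Let $\pi:S\to\PP^1$ be the restriction of a map of degree $k$ on the compactification. The measure $\nu=\pi_*\mu$ has total mass $A$, and it has no atoms because the fibers of $\pi$ are finite. Fix $j\ge1$ and take annuli $U_1,\dots,U_j$ as in Theorem \ref{gny}.

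For $U_i=\{r_1\le\delta(\cdot,a)<r_2\}$, let $f_i$ be the Lipschitz function of $\delta=\delta(\cdot,a)$ which equals
$$\frac{2\delta}{r_1}-1\ \text{ on }\ \frac{r_1}{2}\le\delta<r_1,\qquad 1\ \text{ on }U_i,\qquad 2-\frac{\delta}{r_2}\ \text{ on }\ r_2\le\delta<2r_2,$$
and vanishes elsewhere. The first range is empty if $r_1=0$. A spherical disc of radius $r$ has area at most $\pi r^2$, so the Dirichlet integral of $f_i$ is at most $4\pi+4\pi=8\pi$.

Put $u_i=f_i\circ\pi$. The Dirichlet integral is conformally invariant and $\pi$ has degree $k$, so
$$\int_S|\nabla u_i|^2\,d\mu\le8\pi k,\qquad \int_Su_i^2\,d\mu\ge\nu(U_i)\ge\frac{c_1A}{j}.$$
The $u_i$ are bounded and $S$ has finite area, so they lie in $H^1(S)$. Since $S$ is complete, $H^1(S)$ is the domain of the quadratic form of the Laplacian.

The sets $\{u_i\ne0\}$ are pairwise disjoint. Hence the $u_i$ span a space of dimension $j$ on which the Rayleigh quotient is at most $8\pi kj/(c_1A)$. Set
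$$x=\frac{c_1\,\sigma(1-\sigma)\,A}{8\pi k}.$$
If $x\ge1$, take $j=\lfloor x\rfloor$. The Rayleigh quotient is then at most $\sigma(1-\sigma)<\frac14$, and the min-max principle gives $N_S(\sigma)\ge j\ge x/2$. If $x<1$, then $N_S(\sigma)\ge1>x/2$ as well.
\end{proof}

\section{The Density of Small Eigenvalues}
We now bound $N_S(\sigma)$ from above in terms of the short closed geodesics of $S$.

\begin{si}\label{sit}
Throughout this section, we assume the following:
\begin{enumerate}
\item $S=\Gamma\backslash\HH$, where $\Gamma$ is a torsion-free lattice, and $A=\vol(S)$.
\item Every closed geodesic of $S$ has length at least $\ell_0>0$.
\item $\frac12<\sigma\le1$ and $R\ge1$.
\end{enumerate}
\end{si}

\begin{prop}\label{upper}
In Situation \ref{sit},
$$N_S(\sigma)\ \le\ C\,(\sigma-\tfrac12)^{-2}\,R^2\,e^{-(2\sigma-1)R}\,\bigl(A+G_S(R)\bigr).$$
\end{prop}

The proof has three steps.

\medskip
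\noindent\textbf{Step 1}: An eigenfunction with small eigenvalue keeps a definite part of its mass away from the cusps.

\medskip
\noindent\textbf{Step 2}: At each point, the sum of the squares of these eigenfunctions is bounded by a weighted count of short loops through the point.

\medskip
\noindent\textbf{Step 3}: The integral of this count over the part of $S$ away from the cusps is controlled by $A$ and $G_S(R)$.

\subsection{Step 1: The Mass of an Eigenfunction}
At each cusp, conjugate $\Gamma$ so that the cusp is at $\infty$ with stabilizer generated by $z\mapsto z+1$, and write $z=x+iy$. By Shimizu's lemma, the regions $\{y>1\}$ descend to pairwise disjoint embedded neighborhoods of the cusps. Each has area $1$, so $S$ has at most $A$ cusps. Let $S_0$ be the complement in $S$ of the smaller neighborhoods $\{y>e\}$.

\begin{lem}\label{mass}
Let $\varphi$ be a real eigenfunction of $L^2$-norm one, with eigenvalue $\lambda\le\sigma(1-\sigma)$. Then
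$$\int_{S_0}\varphi^2\,d\mu\ \ge\ \tfrac12(\sigma-\tfrac12)^2.$$
\end{lem}
\begin{proof}
Let $\eta=\min(1,\log y)$ on each neighborhood $\{y>1\}$, and $\eta=0$ elsewhere. Then $\eta=1$ outside $S_0$, while $|\nabla\eta|\le1$ and $\nabla\eta$ vanishes outside $S_0$. Testing the eigenvalue equation against $\eta^2\varphi$ gives
$$\int_S|\nabla(\eta\varphi)|^2\,d\mu=\lambda\int_S\eta^2\varphi^2\,d\mu+\int_S|\nabla\eta|^2\varphi^2\,d\mu.$$
The function $u=\eta\varphi$ is supported in the cusp neighborhoods and vanishes on $y=1$. Hardy's inequality in the variable $y$ yields
$$\int_S|\nabla u|^2\,d\mu\ge\iint u_y^2\,dx\,dy\ge\frac14\iint\frac{u^2}{y^2}\,dx\,dy=\frac14\int_Su^2\,d\mu,$$
where the double integrals are summed over the cusps.

Write $M=\int_{S_0}\varphi^2\,d\mu$. Since $\frac14-\lambda\ge(\sigma-\frac12)^2$, the two displays give $\int_S\eta^2\varphi^2\,d\mu\le(\sigma-\frac12)^{-2}M$. Therefore
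$$1\le M+\int_S\eta^2\varphi^2\,d\mu\le2(\sigma-\tfrac12)^{-2}M.\qedhere$$
\end{proof}

\subsection{Step 2: A Pointwise Bound}
For $t\ge0$, define $w(t)=1/\cosh(t/2)$ if $t\le2R$, and $w(t)=0$ otherwise. Put
$$W(z)=\sum_{\gamma\in\Gamma}w\bigl(d(z,\gamma z)\bigr).$$
This is a function on $S$. Let $N=N_S(\sigma)$, and let $\varphi_1,\dots,\varphi_N$ be real orthonormal eigenfunctions with eigenvalues $s_j(1-s_j)$, where $s_j\ge\sigma$.

\begin{lem}\label{pointwise}
For every $z\in S$,
$$\sum_{j=1}^N\varphi_j(z)^2\ \le\ C\,e^{-(2\sigma-1)R}\,W(z).$$
\end{lem}
\begin{proof}
Lift $z$ to $\HH$, and let
$$F(z')=\bigl|\{\gamma\in\Gamma:\gamma z'\in B(z,R)\}\bigr|.$$
This is a bounded function on $S$ with compact support. By unfolding and Lemma \ref{mean},
$$\langle F,\varphi_j\rangle=\int_{B(z,R)}\varphi_j\,d\mu=m_{s_j}(R)\,\varphi_j(z),\qquad m_{s_j}(R)\ge c\,e^{\sigma R}.$$
Unfolding again and using Lemma \ref{balls},
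$$\|F\|^2=\sum_{\gamma\in\Gamma}\mu\bigl(B(z,R)\cap B(\gamma z,R)\bigr)\le2\pi\cosh(R)\,W(z).$$
The lemma now follows from Bessel's inequality $\sum_j\langle F,\varphi_j\rangle^2\le\|F\|^2$.
\end{proof}

\subsection{Step 3: Counting Loops}
\begin{lem}\label{loops}
We have $\displaystyle\int_{S_0}W\,d\mu\le CR^2\bigl(A+G_S(R)\bigr)$.
\end{lem}
\begin{proof}
Let $\HH_0\subset\HH$ be the preimage of $S_0$. We group the terms of $W$ by conjugacy classes. The class of an element $\gamma$, with centralizer $Z(\gamma)$ in $\Gamma$, contributes
$$\int_{Z(\gamma)\backslash\HH_0}w\bigl(d(z,\gamma z)\bigr)\,d\mu(z).$$
Since $\Gamma$ is torsion-free, there are three cases.

\smallskip
\noindent\textbf{Case 1: the identity.} Its contribution is at most $A$.

\smallskip
\noindent\textbf{Case 2: hyperbolic classes.} These are the classes $\gamma_0^n$ with $\gamma_0\in\cP_S$ and $n\ge1$, and the centralizer is $\langle\gamma_0\rangle$. If $\ell(\gamma_0)>2R$, they contribute nothing. Otherwise, by Lemma \ref{hyp}, the powers of $\gamma_0$ together contribute at most $CR^2e^{-\ell(\gamma_0)/2}$. The total is at most $CR^2G_S(R)$.

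\smallskip
\noindent\textbf{Case 3: parabolic classes.} For each cusp, normalized as in Step 1, these are the classes of $z\mapsto z+n$ with $n\ne0$. The centralizer is the stabilizer of the cusp, and $\HH_0\subset\{y\le e\}$. By Lemma \ref{par}, each cusp contributes at most $4(R+1)(R+2)$. There are at most $A$ cusps, so the total is at most $CR^2A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Integrate the inequality of Lemma \ref{pointwise} over $S_0$. By Lemma \ref{mass}, the left side becomes at least $\frac12(\sigma-\frac12)^2N$. The right side is bounded by Lemma \ref{loops}.
\end{proof}

\section{Final Conclusion}
Let $V$ be a Teichm\"uller curve generated in $\cQ$, and let $S\to V$ be the cover of Proposition \ref{cover}. Then $S$ is in Situation \ref{sit}, with $\ell_0$ depending only on $g$. Write $A=\vol(S)$. We have
\begin{equation}\label{compare}
\vol(V)\le A\le m_0\vol(V),\qquad \gon(S)\le m_0\gon(V),\qquad N_V(\sigma)\le N_S(\sigma).
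\end{equation}
The last two inequalities hold because pencils and eigenfunctions pull back from $V$ to $S$. Moreover $A\ge2\pi$, so $\log A\ge1$, and $\log A$ is comparable to $\log(2+\vol(V))$.

\subsection{Proofs of the Main Results}
\begin{proof}[Proof of Theorem \ref{density}]
Take
$$R=\max\Bigl\{1,\frac{\log A}{h-1}\Bigr\}.$$
Then $R\le\log A$, and $G_S(R)\le Ce^{(h-1)R}\le CA$ by Proposition \ref{cover}(4). Proposition \ref{upper} gives
\begin{equation}\label{NS}
N_S(\sigma)\le C\,(\sigma-\tfrac12)^{-2}\,A^{1-\frac{2\sigma-1}{h-1}}\,\log^2A.
\end{equation}
The theorem follows from \eqref{compare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\sigma=1-1/(4\log A)$. Then $\frac34\le\sigma<1$, and
$$\sigma(1-\sigma)\ge\frac{3}{16\log A},\qquad A^{-\frac{2\sigma-1}{h-1}}=e^{\frac{1}{2(h-1)}}\,A^{-\frac{1}{h-1}}.$$
Comparing Proposition \ref{lower} with \eqref{NS}, we obtain
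$$\frac{c\,A}{\gon(S)\,\log A}\ \le\ N_S(\sigma)\ \le\ C\,A^{1-\frac1{h-1}}\,\log^2A.$$
Hence $\gon(S)\ge cA^{1/(h-1)}/\log^3A$, and the theorem follows from \eqref{compare}.
\end{proof}

\begin{ex}
Let $X$ be a square-tiled surface of genus $g$ with $n$ zeros, whose Veech group has index $N$ in $\PSL_2(\ZZ)$. Then $\vol(V)=\pi N/3$ and $h=2g+n-1$. So
$$\gon(V)\ \ge\ c\,\frac{N^{1/(2g+n-2)}}{\log^3(2+N)}.$$
\end{ex}

\begin{rem}
The dependence on $g$ cannot be removed. By a theorem of Ellenberg and McReynolds (\cite{EMc}), every finite index subgroup of $\Gamma(2)$ containing $-1$ is the Veech group of a square-tiled surface. If $g$ is allowed to vary, there are therefore rational Teichm\"uller curves of arbitrarily large volume.
\end{rem}

\subsection{Two Finiteness Statements}
\begin{cor}\label{count}
For every $k\ge1$, at most $Ck^{h^2}$ Teichm\"uller curves generated in $\cQ$ have gonality at most $k$. In particular, at most $Ck^{(6g-6)^2}$ Teichm\"uller curves in $\cM_g$ have gonality at most $k$.
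\end{cor}
\begin{proof}
Suppose $\gon(V)\le k$. By Theorem \ref{main} and \eqref{compare}, $A\le Ck^{h-1/2}$.

We claim that $S$ has a short closed geodesic. Let $R=(1+\frac1{2h})\log A+C_1$, where $C_1\ge1$. If $S$ has no closed geodesic of length at most $2R$, then $G_S(R)=0$, and Proposition \ref{upper} with $\sigma=1$ gives $e^R\le CR^2A$. On the other hand,
$$e^R=e^{C_1}A^{1+\frac1{2h}},\qquad R^2\le C\,C_1^2\,A^{\frac1{2h}}.$$
These are incompatible once $C_1$ is large enough in terms of $g$. We fix such a $C_1$.

The $\PSL_2(\RR)$-orbit generating $V$ then contains a closed orbit of the Teichm\"uller flow of period at most $R$, where
$$e^{hR}\le CA^{h+1/2}\le Ck^{h^2}.$$
Distinct Teichm\"uller curves are generated by disjoint $\PSL_2(\RR)$-orbits. The first assertion therefore follows from Theorem \ref{emr}, and the second by summing over the strata.
\end{proof}

Every Teichm\"uller curve can be defined over a number field (\cite{McM}), so one may ask about its algebraic points.

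\begin{cor}\label{points}
Fix $g\ge2$ and an integer $d\ge1$. With at most $Cd^{(6g-6)^2}$ exceptions, every Teichm\"uller curve $V$ in $\cM_g$ has the following property: for every model of $V$ over a number field $K$, there are only finitely many points of $V$ of degree at most $d$ over $K$.
\end{cor}
\begin{proof}
Suppose that some model has infinitely many points of degree at most $d$. This remains true after a finite extension of $K$, so we may assume that there is a rational point. Frey's theorem (\cite{Frey}) then gives $\gon(V)\le2d$, and Corollary \ref{count} applies.
\end{proof}

\appendix
\section{Technical Results on the Hyperbolic Plane}
We keep $R\ge1$, and the function $w$ of Section 5.

\subsection{Balls}
\begin{lem}\label{balls}
For $z,z'\in\HH$,
$$\mu\bigl(B(z,R)\cap B(z',R)\bigr)\le2\pi\cosh(R)\,w\bigl(d(z,z')\bigr).$$
\end{lem}
\begin{proof}
Let $t=d(z,z')$. If $t>2R$, the intersection is empty. Otherwise let $o$ be the midpoint of $z$ and $z'$. For any $p\in\HH$, the hyperbolic law of cosines gives
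$$\cosh d(p,z)+\cosh d(p,z')=2\cosh(t/2)\cosh d(p,o).$$
So the intersection lies in the closed ball about $o$ whose radius $\rho$ satisfies $\cosh\rho=\cosh R/\cosh(t/2)$. This ball has area $2\pi(\cosh\rho-1)$.
\end{proof}

\begin{lem}\label{mean}
Let $\frac12<s\le1$, and let $\varphi$ be an eigenfunction of the Laplacian on $\HH$ with eigenvalue $s(1-s)$. Then
$$\int_{B(z,R)}\varphi\,d\mu=m_s(R)\,\varphi(z),\qquad\text{where }\ m_s(R)=\int_{B(i,R)}y^s\,d\mu.$$
Moreover, $m_s(R)\ge c\,e^{sR}$ with an absolute constant $c>0$.
\end{lem}
\begin{proof}
The average of $\varphi$ over the rotations about $z$ is a smooth radial eigenfunction, and such a function is determined by its value at $z$. So the integral equals $\varphi(z)$ times a number depending only on $s$ and $R$. The eigenfunction $y^s$, with $z=i$, identifies this number.

The ball $B(i,R)$ contains $B(ie^{R-1},1)$, on which $y\ge e^{R-2}$. Hence
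$$m_s(R)\ge2\pi(\cosh1-1)\,e^{s(R-2)}\ge c\,e^{sR}.\qedhere$$
\end{proof}

\subsection{Orbital Integrals}
\begin{lem}\label{hyp}
Let $\gamma_0$ be a hyperbolic isometry with translation length $\ell$, where $\ell_0\le\ell\le2R$. Then
$$\sum_{n\ge1}\int_{\langle\gamma_0\rangle\backslash\HH}w\bigl(d(z,\gamma_0^nz)\bigr)\,d\mu(z)\le CR^2e^{-\ell/2}.$$
\end{lem}
\begin{proof}
Use Fermi coordinates $(t,\rho)\in[0,\ell)\times\RR$ about the axis of $\gamma_0$. Then $d\mu=\cosh\rho\,dt\,d\rho$, and the displacement $D=d(z,\gamma_0^nz)$ satisfies
$$\sinh(D/2)=\sinh(n\ell/2)\cosh\rho.$$
If $D\le2R$, then $e^{|\rho|}\le2\cosh\rho\le e^R/\sinh(\ell_0/2)$, so $|\rho|\le CR$. Since $w(D)\le1/\sinh(D/2)$, the $n$-th integral is at most $CR\,\ell/\sinh(n\ell/2)$. Finally, $\ell\le2R$ and
$$\sum_{n\ge1}\frac1{\sinh(n\ell/2)}=\sum_{n\ge1}\frac{2e^{-n\ell/2}}{1-e^{-n\ell}}\le\frac{2e^{-\ell/2}}{(1-e^{-\ell_0})(1-e^{-\ell_0/2})}.\qedhere$$
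\end{proof}

\begin{lem}\label{par}
We have
$$\sum_{n\ne0}\int_0^e\!\!\int_0^1w\bigl(d(z,z+n)\bigr)\,\frac{dx\,dy}{y^2}\le4(R+1)(R+2).$$
\end{lem}
\begin{proof}
The displacement $D=d(z,z+n)$ satisfies $\sinh(D/2)=|n|/2y$. Hence $w(D)\le2y/|n|$, and $w(D)=0$ unless $|n|\le ye^R$. In particular, only $y\ge e^{-R}$ contributes. For $y\le e$, the sum over $n$ is at most
$$4y\sum_{1\le n\le e^{R+1}}\frac1n\le4y(R+2).$$
Integrating against $dy/y^2$ over $[e^{-R},e]$ gives the claim.
\end{proof}

\begin{thebibliography}{EMR19}

\bibitem[Abr96]{Abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), no. 20.

\bibitem[EHK12]{EHK} J. S. Ellenberg, C. Hall and E. Kowalski, \emph{Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. \textbf{161} (2012).

\bibitem[EMc12]{EMc} J. S. Ellenberg and D. B. McReynolds, \emph{Arithmetic Veech sublattices of $\SL(2,\ZZ)$}, Duke Math. J. \textbf{161} (2012).

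\bibitem[EM11]{EM} A. Eskin and M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. \textbf{5} (2011).

\bibitem[EMR19]{EMR} A. Eskin, M. Mirzakhani and K. Rafi, \emph{Counting closed geodesics in strata}, Invent. Math. \textbf{215} (2019).

\bibitem[Fre94]{Frey} G. Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. \textbf{85} (1994).

\bibitem[GNY04]{GNY} A. Grigor'yan, Y. Netrusov and S.-T. Yau, \emph{Eigenvalues of elliptic operators and geometric applications}, Surveys in Differential Geometry IX, International Press, 2004.

\bibitem[Hux86]{Hux} M. N. Huxley, \emph{Exceptional eigenvalues and congruence subgroups}, The Selberg trace formula and related topics, Contemp. Math. \textbf{53}, Amer. Math. Soc., 1986.

\bibitem[HT12]{HT} J.-M. Hwang and W.-K. To, \emph{Injectivity radius and gonality of a compact Riemann surface}, Amer. J. Math. \textbf{134} (2012).

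\bibitem[Iwa02]{Iwa} H. Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[JM23]{JM} L. Jeffreys and C. Matheus, \emph{Non-planarity of $\SL(2,\ZZ)$-orbits of origamis in $\mathcal H(2)$}, Bull. Lond. Math. Soc. \textbf{55} (2023).

\bibitem[Kor93]{Kor} N. Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. \textbf{37} (1993).

\bibitem[McM09]{McM} C. T. McMullen, \emph{Rigidity of Teichm\"uller curves}, Math. Res. Lett. \textbf{16} (2009).

\bibitem[MR22]{MR} A. Mohammadi and K. Rafi, \emph{Benjamini-Schramm convergence of periodic orbits}, Geom. Dedicata (2022).

\bibitem[Muk14]{Muk} R. E. Mukamel, \emph{Orbifold points on Teichm\"uller curves and Jacobians with complex multiplication}, Geom. Topol. \textbf{18} (2014).

\bibitem[SX91]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991).

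\bibitem[SW10]{SW} J. Smillie and B. Weiss, \emph{Finiteness results for flat surfaces: large cusps and short geodesics}, Comment. Math. Helv. \textbf{85} (2010).

\bibitem[TZ18]{TZ} D. Torres-Teigell and J. Zachhuber, \emph{Orbifold points on Prym-Teichm\"uller curves in genus 3}, Int. Math. Res. Not. (2018).

\bibitem[Vee89]{Veech} W. A. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989).

\bibitem[YY80]{YY} P. C. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{7} (1980).

\bibitem[Zog87]{Zog} P. G. Zograf, \emph{Small eigenvalues of automorphic Laplacians in spaces of parabolic forms}, J. Soviet Math. \textbf{36} (1987).

\end{thebibliography}
\end{document}
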